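\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Failure of unique continuation for bendings]
{Failure of unique continuation\\ for bendings of smooth surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth surfaces of nonpositive curvature, arbitrarily close to
a circular cone, which bend isometrically on one side of a nowhere asymptotic
circle and stay fixed on the other side. Thus uniqueness in the
noncharacteristic Cauchy problem for isometric embeddings into $\RR^3$ fails
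in the class $\mathcal C^\infty$. It follows that some closed convex surfaces
are smooth limits of bendable surfaces.\\

\noindent{\sc Keywords.} isometric embeddings, bendings, unique continuation,
weakly hyperbolic systems

\noindent{\sc Mathematics Subject Classification.} 53A05, 53C24, 35A02, 35L80
\end{abstract}

\maketitle

\section{Introduction}

Whether a surface can be bent while one of its curves is held fixed is one of
the oldest questions about inextensible surfaces. The classical answer, going
back to Jellett \cite{Je} and Darboux \cite{Da}, is that the surface cannot
move near the curve unless the curve is asymptotic. Indeed, a curve of nonzero
normal curvature is noncharacteristic for the Gauss--Codazzi equations, and
fixing it during a bending fixes their Cauchy data. In shell theory, this
principle serves to decide which boundary conditions inhibit pure bending
\cite{Ch}. Related uniqueness statements enter the rigidity theorems for tight
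surfaces \cite{Ni,HK}.

The classical argument is complete for analytic surfaces. For smooth surfaces,
it is justified by the theory of hyperbolic systems where the Gauss curvature
is negative, and by elliptic unique continuation where it is positive. For the
latter we refer to Ghomi and Spruck \cite{GS}, who also treat nonnegative
curvature under conditions on the parabolic points. Neither theory applies at a
general zero of the curvature, and we know of no earlier proof or
counterexample there. The examples known to us, of isometric surfaces which
agree on an open set, separate along asymptotic curves. This is so when a bump
is reflected in a plane, and also in the recent construction of Ghomi, Qiu,
Raffaelli and Zhang \cite{GQRZ}.

\medskip

Here we show that the principle is false for $\mathcal C^\infty$ surfaces. We
find a smooth one-parameter family of isometric embeddings of an annulus which
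all coincide outside a band bounded by two circles, and which differ in every
neighborhood of either circle. The embeddings are as close as we please, in any
given $\mathcal C^r$ norm, to a circular cone. In particular both circles are
nowhere asymptotic, and there are no planar points. The curvature is negative
inside the band and zero outside.

The band can be inserted into any closed surface which contains a conical zone.
Hence the unbendability of closed convex surfaces \cite{Po} does not persist
under $\mathcal C^\infty$ small perturbations. We do not claim the existence of
closed bendable surfaces as new: a smooth flexible sphere has been announced by
Hu, in a preprint which we know only from the account in \cite{ARS}.

Our metric is rotationally symmetric, while its embedding is symmetric only
outside the band. Rotating the nonsymmetric part then gives a bending, of the
classical sliding type. The difficulty is to make a nonzero solution of the
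Gauss--Codazzi system vanish at a finite height. The system linearized at a
surface of revolution cannot do this, because each of its Fourier modes obeys a
regular ordinary differential equation. We use the curvature of the meridian as
a control. A very small change of it traps pairs of high modes with nearby
frequencies, and the quadratic interaction of each pair acts on one low mode.
In this way all low modes are cancelled, leaving an exponentially small error.
The step is repeated infinitely often at both ends of the band.

The resulting curvature vanishes to infinite order on the two circles. Our
argument says nothing about zeros of finite order, or about surfaces of
nonnegative curvature.

\medskip

Several of the ideas have appeared before. The equation for the modes, and the
use of broken meridians to make them resonate, are due to Cohn-Vossen
\cite{CV}. Alencar, Rosenberg and Silva Neto \cite{ARS} prove local rigidity of
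spheres of revolution when resonance is quantitatively absent; like them, we
control the angular mean by the closing of the moving frame. Amplification by
small oscillating coefficients underlies the linear weakly hyperbolic examples
of Colombini, Jannelli and Spagnolo \cite{CS,CJS}. Nonuniqueness for a
specially designed nonlinear system was obtained by M\'etivier \cite{Me}.
Cancelling an error by products of fast oscillations is the idea of Nash
\cite{Na}, and inverse cascades of this kind were used for the Navier--Stokes
equations in \cite{CP,CDP}.

In section \ref{sec_rev} we write down the equations, and in section
\ref{sec_cauchy} we prove a stability estimate for them. The trapped modes are
constructed in section \ref{sec_string}. Their interaction is computed in
section \ref{sec_modes}, which leads to the cancellation result of Theorem
\ref{th_block}. The main results, Theorem \ref{th_main} and Corollary
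\ref{cor_convex}, are derived in section \ref{sec_main}.

\section{Isometric immersions of surfaces of revolution}\label{sec_rev}

Fix a nonconstant affine function $\rho_0$, positive on $[-2,2]$, and let
$\TT=\RR/2\pi\ZZ$. Given a smooth function $0\le q\le q_*$ on an interval in
$[-2,2]$ containing $0$, define $\rho$ by:
\begin{equation}\label{rho}
\rho''=q\rho,\qquad \rho(0)=\rho_0(0),\qquad \rho'(0)=\rho_0'(0).
\end{equation}
We take $q_*\le 1/4$ so small that $\rho$ and $|\rho'|$ are bounded above and
below by positive constants. The letter $C$ stands for constants depending only
on $\rho_0$ and on fixed cut-off functions. The surface
$X_\rho(z,\theta)=(\rho(z)\cos\theta,\rho(z)\sin\theta,z)$ has the metric:
$$ \mathfrak g=E\dd z^2+\rho^2\dd\theta^2,\qquad E=1+\rho'^2, $$
whose Gauss curvature is $-q/E^2$. To a pair $U=(u,v)$ of functions of
$(z,\theta)$ with $1+Eu>0$ we associate:
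$$ R=R(U)=\frac{v^2-qu^2}{1+Eu},\qquad \mathsf l=1+Eu,\quad \mathsf m=Ev,\quad
\mathsf n=-q+qEu+E^2R, $$
$$ \Pi=\frac{\rho}{\sqrt E}\big(\mathsf n\dd z^2+2\mathsf m\dd z\dd\theta
+\mathsf l\dd\theta^2\big). $$
For $U=0$ this is the second fundamental form of $X_\rho$ with respect to the
inner normal.

\begin{lemma}\label{lem_GC}
The pair $(\mathfrak g,\Pi)$ satisfies the Gauss--Codazzi equations if and only
if:
\begin{equation}\label{S}
u_z-v_\theta=\rho\rho'R,\qquad
(\rho^2v)_z-\rho^2q\,u_\theta=\rho^2E\,R_\theta.
\end{equation}
\end{lemma}
\begin{proof}
The Gauss equation $\mathsf{ln}-\mathsf m^2=-q$ holds by the definition of $R$.
Put $b=\rho\rho'/E$, so that $E'=2bqE$. The nonzero Christoffel symbols are
$\Gamma^z_{zz}=bq$, $\Gamma^\theta_{z\theta}=\rho'/\rho$ and
$\Gamma^z_{\theta\theta}=-b$, and the Codazzi equations read:
\begin{equation}\label{codazzi}
\mathsf l_z-\mathsf m_\theta=b(\mathsf n+q\mathsf l),\qquad
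(\rho^2\mathsf m/E)_z=\rho^2\mathsf n_\theta/E.
\end{equation}
Substituting for $\mathsf l,\mathsf m,\mathsf n$ we get \eqref{S}.
\end{proof}

We call $U$ {\it symmetric} if it is $\pi/2$-periodic in $\theta$, with $u$
even and $v$ odd. The corresponding translation and reflection leave \eqref{S}
invariant.

For fixed $z$ and a continuous $U=U(\theta)$, let $\Omega(\theta)$ be the
skew-symmetric $3\times3$ matrix with:
$$ \Omega_{21}=\rho'/\sqrt E,\qquad \Omega_{31}=\rho v,\qquad
\Omega_{32}=(1+Eu)/\sqrt E. $$
Solve $\mathcal F_\theta=\mathcal F\Omega$, $\mathcal F(0)=\mathrm{Id}$, and
set $T(z,U)=\mathrm{trace}\,\mathcal F(\pi/2)-1$.

\begin{lemma}\label{lem_T}
If $U$ is a symmetric solution of \eqref{S}, then $T(z,U(z))$ does not depend
on $z$. Moreover $T(z,0)=0$, and in a fixed ball around $0$ in the supremum
norm the function $T(z,\cdot)$ is $C$-Lipschitz and satisfies:
\begin{equation}\label{Tmon}
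\frac{\mathrm d}{\mathrm d\gamma}\,T\big(z,U+(\gamma,0)\big)\le-1 .
\end{equation}
\end{lemma}
\begin{proof}
The matrix $\Omega$ is the $\theta$-component of the Gauss--Weingarten system
for the frame $(X_z/\sqrt E,X_\theta/\rho,\vec n)$ of an immersion $X$ with the
forms $\mathfrak g,\Pi$. By Lemma \ref{lem_GC} this system is integrable, so
its monodromies over a period at different heights are conjugate. For
$U=(\gamma,0)$ the matrix $\mathcal F(\pi/2)$ is a rotation by the angle
$\frac\pi2(1+2\gamma+E\gamma^2)^{1/2}$, whence $T=-\pi\gamma+\mathcal
O(\gamma^2)$. The remaining claims follow, since $T(z,\cdot)$ has uniformly
bounded first and second derivatives near $0$.
\end{proof}

\section{The Cauchy problem in a band of negative curvature}\label{sec_cauchy}

Where $q>0$, the slopes of the asymptotic directions are Riemann invariants
(see \cite{HH}). We write them as:
$$ \frac{-\mathsf m\pm\sqrt q}{\mathsf l}=\sqrt q\,(w_\pm\pm1),\qquad
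w_\pm=-\frac{E\,(v/\sqrt q\pm u)}{1+Eu}. $$
The map $w=(w_+,w_-)\mapsto U$ is $C$-Lipschitz for $|w_\pm|\le3/4$, and its
inverse is $Cq^{-1/2}$-Lipschitz for small $U$. Equations \eqref{codazzi}
become:
\begin{equation}\label{riemann}
\partial_zw_\pm+\sqrt q\,(w_\mp\mp1)\,\partial_\theta w_\pm
=-\frac{q'}{4q}(w_++w_-)+Z_\pm(z,w),
\end{equation}
where $Z_\pm$ are polynomials in $w$ with bounded coefficients:
$$ Z_\pm=(bq-\rho'/\rho)(w_++w_-)-bq\,(w_\pm\pm1)(w_--w_++w_+w_-). $$

For a real function which is periodic in $\theta$ and extends holomorphically
to the strip $|\mathrm{Im}\,\theta|<\sigma$, we denote by $\|f\|_{\sigma,r}$
the supremum of $|\partial_\theta^if|$ over $i\le r$, over that strip and over
the range of $z$ under consideration. We put
$\|f\|_\sigma=\|f\|_{\sigma,0}$ and:
$$ \Gamma(I)=2+\int_I\frac{|q'|}{q}\dd z. $$

\begin{lemma}\label{lem_stab}
Let $q>0$ on a compact interval $I\subset[-1,1]$, let $z_0\in I$ and
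$0<\sigma\le1$. Assume that $\|\tilde w\|_{\sigma,2}\le1$, that $\tilde w$
solves \eqref{riemann} on $I$ up to an error $f$, and that:
$$ \|f\|_\sigma+\|w^0-\tilde w(z_0)\|_\sigma\le\delta\le\sigma e^{-C\Gamma(I)}. $$
Then \eqref{riemann} has a smooth solution on $I\times\TT$ with $w(z_0)=w^0$,
and:
$$ \|w-\tilde w\|_{\sigma/16}\le e^{C\Gamma(I)}\delta/\sigma. $$
Further, any two smooth solutions on $I\times\TT$ which agree at one height
coincide.
\end{lemma}
\begin{proof}
The difference $y=w-\tilde w$ has to solve:
\begin{equation}\label{diff}
\begin{split}
&\partial_zy_\pm+\sqrt q\,(\tilde w_\mp+y_\mp\mp1)\,\partial_\theta y_\pm\\
&\quad=-\frac{q'}{4q}(y_++y_-)+Z_\pm(z,\tilde w+y)-Z_\pm(z,\tilde w)
-\sqrt q\,y_\mp\partial_\theta\tilde w_\pm-f_\pm .
\end{split}
\end{equation}
Starting from $y^0=0$, define $y^{i+1}$ by inserting $y^i$ in the speeds and in
the right hand side. We work in the domain
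$|\mathrm{Im}\,\theta|<\frac\sigma2e^{-|z-z_0|}$, and denote by $Y_i(z)$ the
supremum of $|y^i|+|\partial_\theta y^i|$ over its section at height $z$.

If $Y_i\le1$, then the speeds are real for real $\theta$ and their
$\theta$-derivatives are bounded by $2\sqrt q\le1$. Their imaginary parts are
thus bounded by $|\mathrm{Im}\,\theta|$, and the complex characteristics traced
back to $z_0$ remain in the domain. Integrating the equation and its
$\theta$-derivative along them, and using Cauchy's estimate for the data, we
get:
$$ Y_{i+1}(z)\le\frac{C\delta}{\sigma}
+C\Big|\int_{z_0}^z\Big(1+\frac{|q'|}q\Big)Y_i\Big|. $$
By induction, $Y_i(z)\le C\delta\sigma^{-1}\exp\big(C|\int_{z_0}^z(1+|q'|/q)|\big)\le1$.
The suprema of $|y^{i+1}-y^i|$ obey the same recursive inequality without its
first term. Hence the iterates converge uniformly to a solution holomorphic in
$\theta$, which is smooth in $z$ by the equation. Uniqueness follows from
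\eqref{diff} with $f=0$, by Gronwall's inequality along the real
characteristics.
\end{proof}

By uniqueness, symmetric data give symmetric solutions.

\section{Equation $\psi''+\lambda Q\psi=0$ on a loaded string}\label{sec_string}

Fix an integer $r\ge2$, and let $P$ be a large multiple of $4$. All statements
in this section and the next one hold for $P$ above a threshold depending on
$r$. The symbol $o(1)$ refers to $P\to\infty$, uniformly in all other
parameters. Set:
\begin{equation}\label{scales}
\begin{gathered}
M=P^{40},\qquad N=M^{100},\qquad p=N^2,\qquad h=p^{-10},\\
n_0=200(r+10),\qquad K=M^{10n_0}=h^{-r-10}.
\end{gathered}
\end{equation}
Let $\chi\ge0$ be a smooth even function with integral $1$, supported in
$[-1,1]$ and nonincreasing on $[0,1]$. On $[0,N]$ consider the density:
$$ Q(x)=h+\sum_{n=1}^{N-1}\frac{\mu_n}{h}\,\chi\Big(\frac{x-n}{h}\Big), $$
which describes a light string with a bead of mass $\mu_n$ at each interior
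integer.

To choose the masses, enumerate the set $\{4,8,\dots,P^4\}\times\{1,2,3\}$ as
$(j_m,i_m)$, where $1\le m\le m_*=3P^4/4$. The $m$th {\it well} consists of two
{\it light} beads of mass $2/\nu_m$, placed at:
$$ x_m=i_mN/4+3mP\qquad\mbox{and}\qquad \bar x_m=x_m+n_0+1, $$
and of the $n_0$ beads between them, each of mass $\beta_m$. All remaining
beads have mass $M$. A bead which is not light is called {\it heavy}. The
parameters range over:
\begin{equation}\label{box}
m^2-1/4\le\nu_m\le m^2+1/4,\qquad M\le\beta_m\le M^{40}.
\end{equation}
The light masses lie in $[P^{-8},3]$, and $Q$ restricted to
$[x_m-P,\bar x_m+P]$ is even about the midpoint of this interval.

\begin{lemma}\label{lem_local}
Let $1/2\le\lambda\le2p^2$ and assume that on $[0,N]$:
\begin{equation}\label{string}
\psi'=\omega+f,\qquad \omega'=-\lambda Q\psi+g .
\end{equation}
For $0<n<N$ put $S_n=\max_{|i-n|\le1}|\psi(i)|$, where $i$ is an integer, and
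$F_n=\sup_{[n-1,n+1]}(|f|+|g|)$. Then:
\begin{gather}
|\psi|\le C(S_n+F_n),\qquad|\omega|\le p^3(S_n+F_n)
\qquad\mbox{on }[n-1,n+1],\label{loc1}\\
\psi(n\pm1)-\psi(n)\mp\omega(n)+\tfrac12\lambda\mu_n\psi(n)
=\mathcal O(p^{-4}S_n+F_n).\label{loc2}
\end{gather}
In particular:
\begin{gather}
\psi(n+1)+\psi(n-1)+(\lambda\mu_n-2)\psi(n)
=\mathcal O(p^{-4}S_n+F_n),\label{rec}\\
|\psi(n)|\le8(S_n+CF_n)/\mu_n\qquad\mbox{at each heavy bead.}\label{heavy}
\end{gather}
\end{lemma}
\begin{proof}
Between consecutive integers, $\psi$ differs from its linear interpolant by:
$$ \int\mathcal G(x,y)(\lambda Q\psi-g)(y)\dd y
+\int\partial_y\mathcal G(x,y)f(y)\dd y, $$
where the Dirichlet Green function satisfies
$0\le\mathcal G\le\mathrm{dist}(y,\ZZ)$ and $|\partial_y\mathcal G|\le1$. Since
$\lambda\int\mathcal GQ\le4p^2M^{40}h\le1/2$, the bound on $\psi$ follows. On
the same interval, the mean of $\omega$ is at most $2S_n+F_n$ in modulus and
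its oscillation is at most $Cp^2M^{40}(S_n+F_n)$. This proves \eqref{loc1}.

To get \eqref{loc2}, multiply the second equation by $1-|x-n|$ and integrate
between $n$ and $n\pm1$. By \eqref{loc1}, replacing
$\lambda\int Q\psi\,(1-|x-n|)$ with $\frac12\lambda\mu_n\psi(n)$ costs at most
$Cp^5M^{40}h(S_n+F_n)$. Adding the two formulas gives \eqref{rec}, and hence
\eqref{heavy}.
\end{proof}

The eigenvalues of the problem $\phi''+\Lambda Q\phi=0$, $\phi(0)=\phi(N)=0$
are simple. We normalize the eigenfunctions by $\int Q\phi^2=1$ and
$\phi'(0)>0$, so that they depend continuously on the parameters \eqref{box}.
Write $D_m(x)=\mathrm{dist}(x,\{x_m,\bar x_m\})$ and
$J_n=[n-\frac12,n+\frac12]\cap[0,N]$.

\begin{lemma}\label{lem_spec}
The eigenvalues in $[1/10,p^4)$ form $m_*$ pairs $\Lambda_m^-<\Lambda_m^+$,
with $\Lambda_m^\pm=\nu_m+o(1)$. Their eigenfunctions $\phi=\phi_m^\pm$
satisfy:
\begin{gather}
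|\phi|+p^{-3}|\phi'|\le CP^4e^{-D_m},\label{decay}\\
\int_{J_n}Q\phi^2\le CP^8M^{-1}e^{-2D_m(n)}
\qquad\mbox{for }n\ne x_m,\bar x_m.\label{mass}
\end{gather}
The vectors $\xi^\pm=(2/\nu_m)^{1/2}\big(\phi_m^\pm(x_m),\phi_m^\pm(\bar x_m)\big)$
are orthonormal in $\RR^2$ up to $o(1)$.
\end{lemma}
\begin{proof}
{\bf 1.} For $\psi\in W^{1,2}_0(0,N)$ with $\int\psi'^2=1$ we have
$|\psi|\le\sqrt N$ and $|\psi(x)-\psi(n)|\le|x-n|^{1/2}$. Hence:
$$ \Big|\int Q\psi^2-\sum\mu_n\psi(n)^2\Big|\le N^2\sqrt h=p^{-4}. $$
By the min--max principle, the first $N-1$ numbers $1/\Lambda$ are within
$p^{-4}$ of the reciprocal eigenvalues of the string with point masses $\mu_n$,
and the remaining ones are at most $p^{-4}$. The eigenvalues of that string are
those of the tridiagonal matrix with diagonal entries $2/\mu_n$ and
off-diagonal entries $-(\mu_n\mu_{n+1})^{-1/2}$. The latter are at most
$P^{-16}$ in modulus, since no two light beads are adjacent. This gives the
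first claim.

\smallskip

{\bf 2.} Let $\bar S_n=\max_{|i-n|\le2}|\phi(i)|$. At a light bead of a well
other than the $m$th one, we have $|\Lambda_m^\pm\mu_n-2|\ge P^{-8}$. Its
neighbors are heavy, so \eqref{rec} and \eqref{heavy} yield
$|\phi(n)|\le CP^8M^{-1}\bar S_n$. Together with \eqref{heavy}, this shows that
at every bead except $x_m$ and $\bar x_m$:
$$ |\phi(n)|\le M^{-3/4}\bar S_n,\qquad \mu_n\phi(n)^2\le CM^{-1}\bar S_n^2. $$
Consequently $e^{D_m(n)}|\phi(n)|$ attains its maximum $A$ at $x_m$ or at
$\bar x_m$. By \eqref{loc1}, the integral of $Q\phi^2$ over $J_n$ equals
$\mu_n\phi(n)^2$ up to $\mathcal O(p^{-3}A^2e^{-2D_m(n)})$, with
$\mu_0=\mu_N=0$, and likewise for products of two eigenfunctions. The
normalization now gives $A^2\le2P^8$, and all the remaining claims follow.
\end{proof}

We shall need the gap and the Wronskian of each pair:
$$ \Delta_m=\Lambda_m^+-\Lambda_m^-,\qquad
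W_m=\phi_m^-(\phi_m^+)'-(\phi_m^-)'\phi_m^+. $$

\begin{lemma}\label{lem_gap}
\begin{enumerate}
\item[(i)] If $\beta_m=M^{40}$ then $\Delta_m<K^{-1}$. If $\beta_m=M$ then
$\Delta_m>K^{-1/2}$.
\item[(ii)] Let $K^{-1}\le\Delta_m\le K^{-1/2}$. Then
$|\int QW_m|\ge M\Delta_m$, and whenever $|\Theta|+N|\Theta'|\le C$ on $[0,N]$:
$$ \int QW_m\Theta=\big(\Theta(x_m)+o(1)\big)\int QW_m,\qquad
\int Q(\phi_m^-\phi_m^+)'\Theta=o(1). $$
\end{enumerate}
\end{lemma}
\begin{proof}
We drop the index $m$ from $\Delta,W,\Lambda^\pm,\phi^\pm$. We have
$W'=-\Delta Q\phi^-\phi^+$ and $W(0)=W(N)=0$, so that $|W|\le\Delta$.

\smallskip

{\bf 1.} Assume $\Delta\ge K^{-1}$. On $[x_m-P,\bar x_m+P]$, the reflection
$\check\phi$ of $\phi^-$ solves the same equation as $\phi^-$. By Green's
formula and \eqref{decay}, the integral of $Q\check\phi\,\phi^+$ over this
interval is $\mathcal O(K^2e^{-P})=o(1)$. Thus
$\xi_2^-\xi_1^++\xi_1^-\xi_2^+=o(1)$. Since
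$\xi^+=\pm(-\xi_2^-,\xi_1^-)+o(1)$, all four components have modulus
$2^{-1/2}+o(1)$. Integrating $W'$ and using \eqref{mass} we obtain, with a
fixed sign:
\begin{equation}\label{Wconst}
W=\big(\pm\tfrac12+o(1)\big)\Delta\qquad\mbox{on }
B=[x_m+\tfrac12,\bar x_m-\tfrac12].
\end{equation}
On $J_n$ with $n<x_m$ or $n>\bar x_m$, we get
$|W|\le C\Delta P^8M^{-1}e^{-2D_m(n)}$. Hence:
$$ \int_{[0,N]\setminus B}Q|W|\le CP^8\Delta,\qquad\mbox{while}\qquad
\int_BQ\ge n_0M. $$
This proves the first two claims in (ii). For the third one, multiply the
identity:
$$ (\Lambda^-+\Lambda^+)\,Q\,(\phi^-\phi^+)'
=\Delta QW-2\big((\phi^-)'(\phi^+)'\big)' $$
by $\Theta$ and integrate by parts. Since
$\int|(\phi^\pm)'|^2=\Lambda^\pm\le P^8$, the result is bounded by
$C\Delta^2\int Q+CP^8/N$ plus exponentially small boundary terms.

\smallskip

{\bf 2.} Let $\beta_m=M^{40}$. By \eqref{heavy}, the maximum of
$(\beta_m/9)^{D_m(n)}|\phi^\pm(n)|$ over $x_m\le n\le\bar x_m$ is attained at
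an endpoint. In the middle of $B$ we get from \eqref{loc1}:
$$ |W|\le Cp^3P^8(9/\beta_m)^{n_0-4}\le K^{-2}. $$
In view of \eqref{Wconst}, this excludes $\Delta\ge K^{-1}$.

\smallskip

{\bf 3.} Let $\beta_m=M$ and suppose that $\Delta\le K^{-1/2}$. Name the two
eigenfunctions $\phi_1,\phi_2$ so that $|\phi_1(x_m)|\ge|\phi_2(x_m)|$. Then
$|\phi_1(x_m)|\ge1/3$. Choose $|c|\le1$ such that $y=\phi_2-c\phi_1$ vanishes
at $x_m$. We have $|y'(x_m)|\le3|W(x_m)|\le3\Delta$, and $y$ solves
\eqref{string} with the eigenvalue of $\phi_1$, with $f=0$ and
$|g|\le h^{-2}\Delta$. By \eqref{loc2}, $|y(x_m\pm1)|\le Ch^{-2}\Delta$.
Applying \eqref{rec} $n_0$ times, we find:
$$ |y(\bar x_m)|\le Ch^{-2}M^{2n_0}\Delta\le CM^{4000-3n_0}=o(1). $$
This contradicts the approximate orthonormality of $\xi^-$ and $\xi^+$.
\end{proof}

\section{Interaction and cancellation of modes}\label{sec_modes}

For $k>0$, let $u_k$, $v_k$, $R_k$ be the coefficients of $\cos k\theta$,
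$\sin k\theta$, $\cos k\theta$ in $u$, $v$, $R$ respectively. In the unknowns:
$$ \psi=\rho u_k/k,\qquad \omega=\rho'u_k/k+\rho v_k, $$
the corresponding component of \eqref{S} reads:
\begin{equation}\label{mode}
\psi'=\omega+\frac{\rho^2\rho'}{k}R_k,\qquad
\omega'=-(k^2-1)q\psi+\rho\Big(\frac{\rho'^2}{k}-kE\Big)R_k .
\end{equation}
If $\omega=\psi'$, then $u_k=k\eta$ and $v_k=\eta'$, where $\eta=\psi/\rho$.
Two such modes, of frequencies $k_1$ and $k_2=k_1+j$, contribute
$\eta_1'\eta_2'-k_1k_2q\eta_1\eta_2$ to the coefficient of $\cos j\theta$ in
$v^2-qu^2$. To measure the effect on the mode $j$, take a solution of
$\zeta''+(j^2-1)q\zeta=0$ and put:
$$ G=\rho\zeta'+(j^2-1)\rho'\zeta,\qquad Y=\rho'G+j^2\zeta. $$
Then \eqref{mode} with $k=j$ implies:
\begin{equation}\label{test}
j\,(\zeta'\psi-\zeta\omega)'=\rho\,Y R_j .
\end{equation}

\begin{lemma}\label{lem_triad}
Let $k_1,j\ge2$, $k_2=k_1+j$ and $\Sigma=k_1^2+k_2^2+j^2-2$. Assume that
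$\psi_i''+(k_i^2-1)q\psi_i=\epsilon_i$ and put $\eta_i=\psi_i/\rho$, for
$i=1,2$. Then:
\begin{equation}\label{triad}
\begin{split}
&\int\rho Y(\eta_1'\eta_2'-k_1k_2q\eta_1\eta_2)\dd z\\
&\qquad=\frac{2j(j^2-1)}{\Sigma}\int q\rho'\big(k_1\psi_1'\psi_2\zeta
-k_2\psi_1\psi_2'\zeta+j\psi_1\psi_2\zeta'\big)\dd z+\mathcal E.
\end{split}
\end{equation}
Here $\mathcal E$ consists of boundary terms, bilinear in $(\psi_1,\psi_1')$
and $(\psi_2,\psi_2')$, and of integrals containing a factor $\epsilon_i$. The
other factors are polynomials in $k_i$, $\rho^{\pm1}$, $\rho'$, $q$, $\zeta$,
$\zeta'$, $\psi_i$, $\psi_i'$, of bounded degree and with bounded coefficients.
\end{lemma}
\begin{proof}
We write $\equiv$ for equality up to terms of the type $\mathcal E$, and
$\mathcal V$ for the left hand side. Put $\psi_0=\rho$, $\psi_3=\zeta$, and
$\lambda_1=k_1^2-1$, $\lambda_2=k_2^2-1$, $\lambda_3=j^2-1$. When
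$\epsilon_i=0$, the function $y=\psi_1\psi_2/\rho$ satisfies:
$$ y''+\lambda_3qy=2\rho(\eta_1'\eta_2'-k_1k_2q\eta_1\eta_2). $$
Also $G'=j^2\rho'\zeta'$ and $G''+j^2qG=2j^2q\rho\zeta'$, which gives
$Y''+\lambda_3qY=\rho(q'G+4qG')$. Integrating by parts:
$$ 2\mathcal V\equiv\int\psi_1\psi_2(q'G+4qG')
\equiv\int q\big(3\psi_1\psi_2G'-(\psi_1\psi_2)'G\big). $$
Let $H_{il}$ be the integral of $q\psi_0\psi_1\psi_2\psi_3$ in which the
factors $\psi_i$ and $\psi_l$ are replaced by their derivatives. We have shown
that:
\begin{equation}\label{VH}
2\mathcal V\equiv3j^2H_{03}-H_{13}-H_{23}-\lambda_3(H_{01}+H_{02}).
\end{equation}
Let $H=\int\psi_0'\psi_1'\psi_2'\psi_3'$. Integrating the derivatives of
$\psi_0\psi_1'\psi_2'\psi_3'$ and of the three analogous products, we obtain:
\begin{align*}
H&\equiv\lambda_1H_{23}+\lambda_2H_{13}+\lambda_3H_{12},&
H&\equiv-H_{23}+\lambda_2H_{03}+\lambda_3H_{02},\\
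H&\equiv-H_{13}+\lambda_1H_{03}+\lambda_3H_{01},&
H&\equiv-H_{12}+\lambda_1H_{02}+\lambda_2H_{01}.
\end{align*}
Eliminating $H_{12},H_{13},H_{23}$ from these relations and from \eqref{VH}:
\begin{align*}
\Sigma H&\equiv2(\lambda_1\lambda_2H_{03}+\lambda_1\lambda_3H_{02}
+\lambda_2\lambda_3H_{01}),\\
2\mathcal V&\equiv(3j^2-\lambda_1-\lambda_2)H_{03}
-2\lambda_3(H_{01}+H_{02})+2H.
\end{align*}
Since $k_2-k_1=j$, we have $4\lambda_2-2\Sigma=4jk_1$,
$4\lambda_1-2\Sigma=-4jk_2$ and
$(3j^2-\lambda_1-\lambda_2)\Sigma+4\lambda_1\lambda_2=4j^2\lambda_3$. Hence
$\Sigma\mathcal V\equiv2j\lambda_3(k_1H_{01}-k_2H_{02}+jH_{03})$, which is
\eqref{triad}.
\end{proof}

The factor $\rho'$ in \eqref{triad} is our reason for working near a cone
rather than a cylinder.

\medskip

We now place the string along the meridian. Let $N^{-2}\le d\le N^{-1}$ and
$0\le z_0<z_1=z_0+Nd\le1$. Assume that $q$ is given up to the height $z_0$, and
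that it equals $h(Kd)^{-2}$ near $z_0$. Continue it by:
\begin{equation}\label{qblock}
q(z)=(Kd)^{-2}Q(x),\qquad x=(z-z_0)/d\in[0,N].
\end{equation}
By \eqref{scales}, on $[z_0,z_1]$ we have:
\begin{equation}\label{qbounds}
K^{-3}\le q\le p^{-2}K^{-1},\qquad \|q\|_{\mathcal C^r}\le1/P,\qquad
\Gamma([z_0,z_1])\le N^{3/2}.
\end{equation}
Indeed $\|q\|_{\mathcal C^r}\le C_rK^{-2}N^{2r+4}M^{40}h^{-r-1}$, and each bead
contributes at most $C\log(1/h)$ to $\Gamma$. We also set:
$$ a=e^{-(\log P)^2},\qquad \sigma=K^{-2}. $$
Note that $a$ times any fixed power of $K$ is $o(1)$.

\begin{theorem}\label{th_block}
Let $U^0=U^0(\theta)$ be symmetric, with $T(z_0,U^0)=0$ and
$\|U^0\|_{1/(16P)}\le a^3$. Then there exist parameters \eqref{box} and a
smooth symmetric $\tilde U$ on $[z_0,z_1]\times\TT$ such that:
\begin{enumerate}
\item[(i)] $\|\tilde U\|_\sigma\le K^Ca$, and $\tilde U$ solves \eqref{S} up to
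an error bounded by $\exp(-N^{7/4})$ in $\|\cdot\|_\sigma$.
\item[(ii)] $T(z_0,\tilde U(z_0))=0$ and
$\|\tilde U(z_0)-U^0\|_\sigma\le e^{-N/8}$.
\item[(iii)] $\tilde U(z_1)$ differs from its mean in $\theta$ by at most
$e^{-P^2/2}$ in $\|\cdot\|_\sigma$.
\item[(iv)] At some height, the coefficient of $\cos K\theta$ in $\tilde u$ has
modulus at least $2a$.
\end{enumerate}
\end{theorem}
\begin{proof}
{\bf 1.} We look for $\tilde U(z,\theta)=U(z,\theta,K\theta)$, where:
$$ u=\sum u_{jm}(z)\cos(j\theta+m\varphi),\qquad
v=\sum v_{jm}(z)\sin(j\theta+m\varphi). $$
Here $j\in4\ZZ$, and either $m\ge1$, or $m=0$ and $j\ge0$. For such cosine or
sine series put:
$$ \tn f=\sum e^{|j|/P^2+m/P^4}\sup_{[z_0,z_1]}\varpi_m|f_{jm}|, $$
where $\varpi_0=1$ and $\varpi_m=\exp\mathrm{dist}(x,[N/5,4N/5])$ for $m\ge1$.
This norm is submultiplicative. Hence $R$ is an analytic map near $U=0$, with
$\tn{R(U)-(v^2-qu^2)}\le C\tn U^3$.

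We keep in $U$ only the indices with $|j|,m\le p$. For each of them we impose
\eqref{mode} with $k=j+mK$ and $R_k=R(U)_{jm}$, except that for $j=m=0$ we
impose $u_{00}'=\rho\rho'R_{00}$. Distinct indices give distinct $k$.

For $m\ge1$, the pair $(\psi,d\omega)$ solves \eqref{string} in the variable
$x$, with $\lambda=(k^2-1)/K^2$ and $|f|+|g|\le K^2|R_k|$. These values of
$\lambda$ lie in $[1/2,2p^2]$ and are at least $4/K$ apart. For $1\le m\le m_*$
we call the indices $(0,m)$ and $(j_m,m)$ {\it resonant}, and denote their
values of $\lambda$ by $\lambda_m^-$ and $\lambda_m^+$. Then:
\begin{equation}\label{target}
\lambda_m^-=m^2-K^{-2},\qquad 8/K\le\lambda_m^+-\lambda_m^-\le3P^8/K.
\end{equation}
The parameters \eqref{box} are called {\it tuned} if
$|\Lambda_m^\pm-\lambda_m^\pm|\le1/K$ for all $m\le m_*$. We assume this in
steps 2--4. Lemma \ref{lem_gap} (ii) then applies to every well.

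\smallskip

{\bf 2.} Regard $R$ as given. For $m=0$ we solve the mode equations with
prescribed data at $z_0$. Since $p^2q\le1$, the solution operator is bounded by
$K^C$.

For $m\ge1$ we impose $\psi=0$ at $x=0$ and $x=N$. If the index is resonant,
with the eigenfunction $\phi=\phi_m^\pm$, we replace $g$ by $g-\tau Q\phi$,
where:
$$ \tau=\tau_m^\pm=\int(g\phi-f\phi')\dd x, $$
and we require $\int Q\psi\phi\dd x=0$. In the eigenbasis of $W^{1,2}_0(0,N)$,
solving the problem amounts to dividing by the numbers $1-\lambda/\Lambda$, the
resonant one being omitted. By Lemma \ref{lem_spec} and tuning, their moduli
are at least $K^{-2}$. Therefore $\sup|\psi|\le K^C\sup|R_k|$.

All beads outside $[N/5,4N/5]$ are heavy, and $\varpi_m|\phi|\le CP^4$ by
\eqref{decay}. If the maximum of $\varpi_m(n)|\psi(n)|$ is attained outside
that interval, we bound it by \eqref{heavy}. Together with \eqref{loc1}, this
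gives:
$$ \sup\varpi_m(|\psi|+|\omega|)\le K^C\sup\varpi_m|R_k|. $$
Thus the whole solution operator is bounded by $K^C$ in $\tn\cdot$.

\smallskip

{\bf 3.} For $m\le m_*$ put $j=j_m$, $k_1=mK$, $k_2=mK+j$, and:
$$ c_m=-\frac{j(j^2-1)(k_1+k_2)}{\Sigma\,(Kd)^2}\,\rho'(z_0)\int QW_m\dd x. $$
By Lemma \ref{lem_gap}, $K^{-C}\le|c_m|\le K^C$. We introduce further
parameters:
\begin{equation}\label{box2}
1/2\le s_m\le3/2\quad\mbox{when }i_m\ne2,\qquad |\gamma|\le e^{-N/7},
\end{equation}
and set $s_m=-2$ when $i_m=2$. Let $U^1$ consist of the resonant modes only,
with $\psi=\alpha_m^\pm\phi_m^\pm(x)$ and $\omega=\mathrm d\psi/\mathrm dz$,
where:
$$ \alpha_m^-=a,\qquad \alpha_m^+=a\,e^{-j_m/P^2}s_m/c_m. $$
Then $\tn{U^1}\le K^Ca$. Let $U=U^1+V$, where $V$ solves the problem of step 2
with the source $R(U^1+V)$, its modes with $m=0$ starting from those of
$U^0+(\gamma,0)$. These data have norm at most $CPa^3$. By the contraction
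principle there is a solution, continuous in all the parameters, with:
\begin{equation}\label{Vbound}
\tn V+\tn{R(U)}\le K^Ca^2,\qquad
\tn{R(U)-\big((v^1)^2-q(u^1)^2\big)}\le K^Ca^3.
\end{equation}
The factor $e^{-j_m/P^2}$ in $\alpha_m^+$ matches the weight in the norm, so
the numbers $\vartheta_m^\pm=\tau_m^\pm/\alpha_m^\pm$ satisfy
$|\vartheta_m^\pm|\le K^Ca$. The function $U$ solves all the equations imposed
in step 1, provided that:
\begin{equation}\label{bif}
\lambda_m^\pm-\Lambda_m^\pm=\vartheta_m^\pm\qquad\mbox{for all }m\le m_*.
\end{equation}
Since $\varpi_m=e^{N/5}$ at both ends when $m\ge1$, and the modes of $U^0$ with
$j>p$ are smaller still, we also have:
\begin{equation}\label{start}
\|\tilde U(z_0)-U^0-(\gamma,0)\|_\sigma\le e^{-N/6}.
\end{equation}

\smallskip

{\bf 4.} Fix $m$ with $i_m\ne2$ and let $j=j_m$. Let $L$ be the affine function
of $x$ with $L(i_mN/4)=1$ and $L(N/2)=1/2$. Let $\zeta$ be the solution of
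$\zeta''+(j^2-1)q\zeta=0$ which agrees with $L$ to first order at $z_0$. By
\eqref{qbounds}, $\zeta=L+o(1)$, $\rho'=\rho'(z_0)+o(1)$, and the
$x$-derivatives of $\zeta$ and $\rho'$ are $\mathcal O(1/N)$. With
$(\psi,\omega)$ denoting the mode $(j,0)$ of $U$, define:
$$ O_m=j\,a^{-2}e^{j/P^2}(\zeta'\psi-\zeta\omega)(z_1). $$
We claim that \eqref{bif} implies:
\begin{equation}\label{output}
O_m=s_m-1+o(1).
\end{equation}

The only products of resonant modes which contribute to the index $(j,0)$ are
those of $(0,l)$ and $(j,l)$, for the three wells $l$ with $j_l=j$. Hence
\eqref{test} and \eqref{Vbound} give:
$$ O_m=\sum_{l:\,j_l=j}\frac{s_l}{c_l}\,\mathcal V_l+\mathcal O(K^Ca), $$
where $\mathcal V_l$ is the left hand side of \eqref{triad} for
$\psi_1=\phi_l^-$, $\psi_2=\phi_l^+$ and $k_1=lK$. By \eqref{bif} and
\eqref{decay}, the term $\mathcal E$ there is $\mathcal O(K^Ca)$. Observe that:
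$$ k_1\psi_1'\psi_2-k_2\psi_1\psi_2'
=-\frac{k_1+k_2}{2}(\psi_1\psi_2'-\psi_1'\psi_2)-\frac j2(\psi_1\psi_2)'. $$
Passing to the variable $x$, with $\Theta=\rho'\zeta$, we find that up to
$\mathcal O(K^Ca)$ the number $\mathcal V_l/c_l$ equals:
$$ \frac{1}{\rho'(z_0)\int QW_l}\Big(\int QW_l\Theta
+\frac{j}{k_1+k_2}\int Q\big((\phi_l^-\phi_l^+)_x\Theta
-2\phi_l^-\phi_l^+\rho'\zeta_x\big)\Big). $$
The last integral is $o(1)$ by Lemma \ref{lem_gap} (ii), and
$j/(k_1+k_2)\le\Delta_l\le|\int QW_l|$. The same lemma now yields
$\mathcal V_l/c_l=L(i_lN/4)+o(1)$. The three values of $L$ are $1$ for $l=m$,
$1/2$ for the well with $s_l=-2$, and $0$ for the remaining well. This proves
\eqref{output}.

\smallskip

{\bf 5.} We now choose the parameters in the box $\mathcal B$ given by
\eqref{box} and \eqref{box2}. The functions $\vartheta_m^\pm$, $O_m$ and
$T_0=T(z_0,\tilde U(z_0))$ are continuous on the closed subset of tuned
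parameters. Extend them continuously to $\mathcal B$, keeping the bound
$|\vartheta_m^\pm|\le K^Ca$. Let $\Phi$ be the vector field on $\mathcal B$
whose components along $\nu_m$, $\beta_m$, $s_m$ and $\gamma$ are:
$$ \Lambda_m^--\lambda_m^-+\vartheta_m^-,\qquad
\lambda_m^+-\lambda_m^--\Delta_m-\vartheta_m^++\vartheta_m^-,\qquad
O_m,\qquad -T_0. $$
By Brouwer's theorem, $\mathrm{id}-\Phi$ followed by the nearest point
projection onto $\mathcal B$ has a fixed point. There, a component of $\Phi$
can be positive only if its coordinate is minimal, and negative only if its
coordinate is maximal.

For $\nu_m$ and $\beta_m$ both cases are excluded by \eqref{target}, Lemma
\ref{lem_spec} and Lemma \ref{lem_gap} (i). So these components vanish, the
fixed point is tuned, and \eqref{bif} holds. For $s_m$ both cases are now
excluded by \eqref{output}, and for $\gamma$ by \eqref{start} and Lemma
\ref{lem_T}. Thus $\Phi=0$ at the fixed point, and (ii) follows. For each
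$0<j\le P^4$ the two functions $\zeta$ used in step 4 are independent, so the
mode $(j,0)$ vanishes at $z_1$.

\smallskip

{\bf 6.} For $|\mathrm{Im}\,\theta|<\sigma$, the modulus of
$e^{\pm\mathrm i(j+mK)\theta}$ is at most the square root of the weight
$e^{|j|/P^2+m/P^4}$. Hence $\|\tilde U\|_\sigma\le\tn U\le K^Ca$. The error in
\eqref{S} comes from the modes of $R(U)$ with $|j|>p$ or $m>p$, differentiated
at most once in $\theta$. It is bounded by $K^Ce^{-p/(3P^4)}$, which gives (i).
At $z_1$ the nonconstant modes which remain have $m\ge1$ or $j>P^4$, which
gives (iii). Finally, $|\phi_1^-|\ge1/3$ at one of the points $x_1$,
$\bar x_1$, and there $|u_{01}|\ge Ka/C$ by \eqref{Vbound}. This gives (iv).
\end{proof}

\section{The non-uniqueness result}\label{sec_main}

The following notion collects the bounds which we carry from one step of the
construction to the next.

\begin{definition}
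A band of complexity $P$ is a triple $(I,q,U)$, where
$I=[z_-,z_+]\subset(-1,1)$ contains $0$, the function $q$ is smooth on $I$ and
constant near each endpoint, and $U$ is a symmetric solution of \eqref{S} on
$I\times\TT$ with $T=0$, such that:
$$ 1/P\le q\le q_*,\qquad \Gamma(I)\le P,\qquad \|w\|_{1/P,2}\le1/2-1/P. $$
\end{definition}

\begin{proposition}\label{prop_step}
For every $r\ge2$ there is $P(r)$ with the following property. Let $P\ge P(r)$
be a multiple of $4$, let $K$ and $a$ be as above, and put $\hat P=K^3$. Let
$(I,q,U)$ be a band of complexity $P$ with $\|U(z_+)\|_{1/P}\le a^4$, and let
$1/P\le\ell<1-z_+$. Then $q$ can be extended so that there is a band
$([z_-,z_++\ell],q,\hat U)$ of complexity $\hat P$ satisfying:
\begin{enumerate}
\item[(i)] $\|\hat U-U\|_{1/\hat P,r}\le e^{-P}$ on $I$.
\item[(ii)] On $[z_+,z_++\ell]$ we have $\|\hat U\|_{1/\hat P,r}\le1/P$, and
$\|q\|_{\mathcal C^i}\le C_i\ell^{-i}q(z_+)+1/P$ for $i\le r$.
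\item[(iii)] $\|\hat U(z_++\ell)\|_{1/\hat P}\le e^{-P}$ and
$q(z_++\ell)\le1/P$.
\item[(iv)] At some height, the coefficient of $\cos K\theta$ in $\hat u$ has
modulus at least $a$.
\end{enumerate}
The same holds at the lower end of $I$.
\end{proposition}
\begin{proof}
{\bf 1.} Put $z_0=z_++\ell/2$, $z_1=z_++\ell$ and $d=\ell/(2N)$. On $[z_+,z_0]$
let $q$ decrease from $q(z_+)$ to $h(Kd)^{-2}$, by means of a fixed rescaled
cut-off function which is constant near both ends. Then
$\Gamma([z_+,z_0])\le2+3\log K$. By Lemma \ref{lem_stab} with $\tilde w=0$, the
solution $U$ extends to this interval, with $\|w\|_{1/(16P)}\le K^Ca^4$ there.
In view of Lemma \ref{lem_T}, we may apply Theorem \ref{th_block} to
$U^0=U(z_0)$. It defines $q$ and $\tilde U$ on $[z_0,z_1]$.

\smallskip

{\bf 2.} Let $\hat U$ be the solution of \eqref{S} with
$\hat U(z_0)=\tilde U(z_0)$. We construct it by applying Lemma \ref{lem_stab}
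twice, in the strip of half-width $\sigma/2$. On $[z_-,z_0]$ we compare with
$U$; here $\Gamma\le2P$ and $\delta=K^Ce^{-N/8}$. On $[z_0,z_1]$ we compare
with $\tilde U$; here $\Gamma\le N^{3/2}$ and $\delta=K^C\exp(-N^{7/4})$. In
both cases the difference of the Riemann invariants is at most $e^{-N/9}$ in
$\|\cdot\|_{\sigma/32}$.

Cauchy's estimates and \eqref{qbounds} now give (i), (ii), (iv), and the bounds
required of a band of complexity $\hat P$. We have $T=0$ along $\hat U$ by
Lemma \ref{lem_T}. The nonconstant part of $\hat U(z_1)$ is at most
$2e^{-P^2/2}$. Since $T(z_1,\hat U(z_1))=0$, the same lemma bounds its mean by
$Ce^{-P^2/2}$. This proves (iii). The lower end is treated by changing the
signs of $z$ and $v$.
\end{proof}

Let $\mathcal R_t$ denote the rotation by the angle $t$ about the vertical
axis.

\begin{theorem}\label{th_main}
For every $r\ge2$ and $\varepsilon>0$ there is a $\mathcal C^\infty$ embedding
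$X:[-2,2]\times\TT\to\RR^3$ with $\|X-X_{\rho_0}\|_{\mathcal C^r}<\varepsilon$,
such that:
\begin{enumerate}
\item[(i)] The Gauss curvature is negative for $|z|<1$ and zero for $|z|\ge1$.
Every curve $z=\mathrm{const}$ has nowhere vanishing normal curvature.
\item[(ii)] The embeddings $X_t(z,\theta)=\mathcal R_{-t}X(z,\theta+t)$,
$t\in\RR$, all induce the same metric, and $X_t=X$ for $|z|\ge1$.
\item[(iii)] For all small $t\ne0$ and every $z_*\in[-1,1]$, the maps $X_t$ and
$X$ do not coincide in any neighborhood of the curve $z=z_*$.
\end{enumerate}
\end{theorem}
\begin{proof}
{\bf 1.} Let $P_0$ be a large multiple of $4$. We start from the band
$I=[-\frac12,\frac12]$, $q=1/P_0$, $U=0$. At the step $n=0,1,2,\dots$ we apply
Proposition \ref{prop_step} with $P=P_n$, with an integer $r_n$ in place of
$r$, and with $\ell_n=2^{-2-\lfloor n/2\rfloor}$. We do so at the upper end for
even $n$ and at the lower end for odd $n$. The intervals obtained exhaust
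$(-1,1)$.

By \eqref{scales}, $P_{n+1}=P_n^{A(r_n)}$, where $A\ge2$ is an increasing
function. We take $r_0=r$. We let $r_n=r_{n-1}+1$ if this choice satisfies:
$$ P_n\ge P(r_n)\qquad\mbox{and}\qquad A(r_n)\le\log P_n, $$
and $r_n=r_{n-1}$ otherwise. For large $P_0$ both inequalities then hold for
all $n$, and $r_n\to\infty$. Put $P_{-2}=P_{-1}=P_0$, and note that
$\log P_n\le(\log P_{n-2})^4$. By (i) and (iii) of the proposition, at the end
to be treated in the step $n$ we have $q\le1/P_{n-2}$ and:
$$ \|U\|_{1/P_n}\le e^{-P_{n-2}}+e^{-P_{n-1}}\le e^{-4(\log P_n)^2}. $$
Hence the construction continues indefinitely.

\smallskip

{\bf 2.} On the interval added in the step $n$ we have
$\|q\|_{\mathcal C^i}\le C_i\ell_n^{-i}/P_{n-2}$ for $i\le r_n$. Since
$P_{n+1}\ge P_n^2$, the function $q$, extended by zero, is smooth on $[-2,2]$.
Its $\mathcal C^r$ norm tends to $0$ as $P_0\to\infty$.

The solutions converge locally uniformly in $(-1,1)$, with all
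$\theta$-derivatives, to a symmetric limit $U$. On the $n$th added interval
$|\partial_\theta^iU|\le2/P_n$ for $i\le r_n$, and on the initial interval the
same holds with $n=0$. Extend $U$ by zero to $|z|\ge1$. All its
$\theta$-derivatives are then continuous. The system \eqref{S} has the form
$U_z=\mathcal N(z,U,U_\theta)$, with $\mathcal N$ smooth and
$\mathcal N(z,0,0)=0$, and it holds on $[-2,2]$ after integration in $z$. By
induction on the number of $z$-derivatives, $U$ is a smooth solution, and
$\|U\|_{\mathcal C^r}\to0$ as $P_0\to\infty$. The corrections made after the
first step add up to less than $\frac14e^{-(\log P_0)^2}$, so part (iv) of the
proposition shows that $U_\theta\not\equiv0$.

\smallskip

{\bf 3.} By Lemma \ref{lem_GC} and Bonnet's theorem, there is a unique
immersion $X$ of $[-2,2]\times\RR$ with the fundamental forms $\mathfrak g$ and
$\Pi$, which equals $X_\rho$ for $z\le-1$. Each $X_t$ induces $\mathfrak g$,
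equals $X_\rho$ for $z\le-1$, and corresponds to the solution $U(z,\theta+t)$.
By uniqueness $X_{\pi/2}=X$, so $X$ is $2\pi$-periodic in $\theta$.

For $z\ge1$ we have $X=\mathcal A\circ X_\rho$, where $\mathcal A$ is a proper
rigid motion. It commutes with $\mathcal R_{\pi/2}$, so it is a screw motion
about the vertical axis, and it commutes with every $\mathcal R_t$. This gives
(ii). By continuous dependence in the Gauss--Weingarten system,
$X\to X_{\rho_0}$ in $\mathcal C^r$ as $P_0\to\infty$. In particular $X$ is an
embedding when $P_0$ is large. Claim (i) holds because the curvature is
$-q/E^2$ and $1+Eu>0$.

Finally, if $X_t=X$ near the curve $z=z_*$, then $U(z,\cdot+t)=U(z,\cdot)$ for
some $z\in(-1,1)$. By the uniqueness part of Lemma \ref{lem_stab}, this holds
for all $z\in(-1,1)$. Such $t$ form a closed subgroup of $\RR$, which is
discrete since $U_\theta\not\equiv0$. This proves (iii).
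\end{proof}

\begin{corollary}\label{cor_convex}
Let $S\subset\RR^3$ be a smooth closed embedded surface which contains the zone
between two parallels of a circular cone. Then $S$ is a limit, in the
$\mathcal C^\infty$ topology, of smooth embedded surfaces which admit
nontrivial smooth bendings. In particular, there are closed convex surfaces
with this property.
\end{corollary}
\begin{proof}
After a similarity, the zone is $X_{\rho_0}([-2,2]\times\TT)$ for some
$\rho_0$. Let $\chi_1(z)$ be a cut-off function supported in $(-2,2)$ and equal
to $1$ near $[-1,1]$. Replace the zone by:
$$ X_{\rho_0}+\chi_1\,(X_t-X_{\rho_0}), $$
with $X_t$ from Theorem \ref{th_main}. For small $\varepsilon$ we get
embeddings of $S$, as close to the inclusion in $\mathcal C^r$ as we wish. By
(ii) they are isometric to each other and independent of $t$ outside the band
$|z|<1$. By (iii) they depend on $t$ inside it, so they do not differ by rigid
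motions. It remains to let $r\to\infty$ and $\varepsilon\to0$. A convex $S$ is
obtained by rotating a smooth closed convex curve which contains a segment
oblique to its axis of symmetry.
\end{proof}

\end{document}
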